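# Variation inequalities for symmetric diffusion semigroups: the sharp class is $L\log\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hong and Ma proved vector-valued variation inequalities for symmetric diffusion semigroups on $L^p$, $1<p<\infty$. We extend them, and the endpoint jump inequality, to $L\log\log L$, for every Banach space of finite martingale cotype. We prove that this Orlicz class is optimal. Even for the scalar maximal function, this improves the classical $L\log L$ theorem that follows from Rota's dilation. We also prove weak type $(1,1)$ variation and jump inequalities for geometric sequences of times, for ergodic averages and for the subordinated Poisson semigroup.

## 1. Introduction

Let $(\Omega,\mu)$ be $\sigma$-finite. A *symmetric diffusion semigroup* is a semigroup $(T_t)_{t\ge0}$ of positive contractions on all $L^p(\Omega)$ that is self-adjoint and strongly continuous on $L^2$ and satisfies $T_t1=1$. Throughout, $(X,|\cdot|)$ is a Banach space of martingale cotype $q\in[2,\infty)$. For scalars, $q=2$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega;X)$ and $p'=p/(p-1)$.

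For an $X$-valued function $u$ on a subset of $\mathbb R$, let
$$V_r(u)=\sup_{t_0<\dots<t_J}\Big(|u(t_0)|^r+\sum_{j=1}^J|u(t_j)-u(t_{j-1})|^r\Big)^{1/r}.$$
Let $N_\lambda(u)$ be the supremum of the $N$ for which there are $s_1<t_1\le s_2<\dots\le s_N<t_N$ with $|u(t_i)-u(s_i)|>\lambda$ for all $i$. We use $\mathcal V(u)$ to denote either
$$V_r(u)\quad(q<r<\infty)\qquad\text{or}\qquad \lambda N_\lambda(u)^{1/q}\quad(\lambda>0).$$
Constants never depend on $\lambda$ or on the semigroup.

### Previous results

The first main theorem of Hong and Ma [HM, Theorem 5.2] states that
$$\|V_r(t^m\partial_t^mT_tf:t>0)\|_p\le C\|f\|_p\qquad(1<p<\infty,\ r>q,\ m\ge0),\tag{1}$$
under an additional interpolation hypothesis on $X$. For the scalar case see Le Merdy and Xu [LX]. Xu [X] removed the interpolation hypothesis. Mirek, Stein and Zorin-Kranich [MSZ, Theorem 1.5] proved the endpoint of (1) for $m=0$, with $\lambda N_\lambda^{1/q}$ in place of $V_r$. Cowling and Leinert [CL] proved that $T_tf\to f$ a.e. as $t\to0$ for $f\in L^p$ with values in any Banach space. All these results require $p>1$.

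Near $L^1$, the best general result I know is on $L\log L$, even for the scalar maximal function. It follows from Rota's dilation [R] and Doob's inequality. Ornstein [O] showed that a.e. convergence can fail in $L^1$ for the powers of a self-adjoint Markov operator; see also Tao [T].

More is known for particular semigroups. For the scalar heat maximal function on $\mathbb R^n$, Spector and Stockdale [SS] obtained the weak $(1,1)$ bound $O(\log n)$. The preprint [WYZ] improves this to $O(\log\log n)$ and gives a dimension-free $L\log\log\log L$ bound. Li, Li and Li [LLL] proved a weak $(1,1)$ bound for the scalar Poisson $g$-function on complete Riemannian manifolds.

### New results

Put $\ell(s)=1+\log s$ for $s\ge1$. For an integer $m\ge0$ and $1<P<\infty$, define
$$\Phi_{m,P}(s)=\begin{cases}s^P,&0\le s\le1,\\ s\,\ell(s)^m\,\ell(\ell(s)),&s\ge1.\end{cases}$$
Thus $\Phi_{0,P}(s)\sim s\log\log s$ as $s\to\infty$.

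**Theorem A.** *Let $f:\Omega\to X$ be strongly measurable with $\int\Phi_{m,P}(|f|)\,d\mu<\infty$. Then $t\mapsto T_tf(x)$ has a version that is $C^m$ on $(0,\infty)$ for a.e. $x$, and for all $\alpha>0$,*
$$\mu\big\{\mathcal V(t^m\partial_t^mT_tf:t>0)>\alpha\big\}\le C\int_\Omega\Phi_{m,P}\Big(\frac{|f|}{\alpha}\Big)\,d\mu.\tag{2}$$
*The constant depends only on $X,q,r,m,P$.*

Integrating (2) against $\alpha^{p-1}d\alpha$, with $1<p<P$, recovers (1) and its improvements by Xu and by Mirek, Stein and Zorin-Kranich. Theorem A also extends the result of [CL].

**Corollary.** *Let $f$ take values in an arbitrary Banach space, with $\int\Phi_{0,P}(|f|)\,d\mu<\infty$. Then $T_tf\to f$ a.e. as $t\to0$, and $T_tf$ converges a.e. as $t\to\infty$.*

For $m=0$, the growth $s\log\log s$ cannot be improved, even for scalar a.e. convergence. No optimality is claimed for $m\ge1$.

**Theorem B.** *Let $\Psi:[0,\infty)\to[0,\infty)$ satisfy $\liminf_{s\to\infty}\Psi(s)/(s\log\log s)=0$. There are a symmetric diffusion semigroup on a probability space and a function $0\le f\in L^1$ with $\int\Psi(f)<\infty$ such that, along rational times,*
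$$\limsup_{t\to0}T_tf=\limsup_{t\to\infty}T_tf=\infty\quad\text{a.e.}$$

On $L^1$ itself we have the following. For an integer $K\ge1$, let $\Lambda_K=\{e^{j/K}:j\in\mathbb Z\}$.

**Theorem C.** *Let $f\in L^1(\Omega;X)$ and $\alpha>0$.*

*(a) We have*
$$\mu\{\mathcal V(T_tf:t\in\Lambda_K)>\alpha\}\le C(1+\log K)\,\|f\|_1/\alpha .$$
*The order $\log K$ is optimal, already for the scalar maximal function.*

*(b) Let $\varphi\in L^1(\mathbb R)$ have bounded variation, and put $A_t^\varphi f=\int\varphi(y)T_{te^{-y}}f\,dy$. Then*
$$\mu\{\mathcal V(A^\varphi_tf:t>0)>\alpha\}\le C_\varphi\|f\|_1/\alpha .$$

In (b), $\varphi(y)=e^{-y}1_{y>0}$ gives the ergodic averages $\frac1t\int_0^tT_s\,ds$. The choice $\varphi(y)=(4\pi)^{-1/2}\exp(y/2-e^y/4)$ gives the subordinated Poisson semigroup at time $\sqrt t$.

### Method and credit

We replace the Calderón–Zygmund decomposition by a vector-valued form of the Chacon–Ornstein filling scheme [CO], run along $\Lambda_K$. Together with Rota's dilation, this gives a bound of order $\log K$. By analyticity, the times in $\Lambda_K$ determine the whole orbit up to an error $e^{-cK}$. A function of height $H$ therefore needs $K\approx\log H$, at a cost of $\log\log H$.

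Sweeping mass under a cap to prove weak type bounds is the idea of [OSS] and [SS], which use partial balayage on $\mathbb R^n$. The paper [SS] also splits frequencies in the variable $\log t$. The norms in Section 3 and the stopping argument in Lemma 3 adapt the interpolation approach of Pisier and Xu [PX] and of [MSZ]. The use of time delays in the counterexample goes back to [O] and [T].

## 2. Quoted results

We may assume that $X$ is complex. We use three known facts.

**(F1) Martingale cotype** ([P2, Chapter 10]; the case $p=1$ follows by Gundy's decomposition). If $M_j=\mathbb E[G\mid\mathcal F_j]$, $0\le j\le J$, is an $X$-valued martingale on a space with measure $\nu$, then for $1\le p<\infty$ and $y>0$,
$$\nu\Big\{\Big(|M_0|^q+\sum_j|M_j-M_{j-1}|^q\Big)^{1/q}>y\Big\}\le C_p\,y^{-p}\|G\|_p^p .$$
It suffices that $\nu$ be $\sigma$-finite on $\mathcal F_0$, since one can split the space into $\mathcal F_0$-sets of finite measure.

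**(F2) Rota's dilation** ([R], [S, Chapter IV]). For any finite set of times containing $0$, there are a $\sigma$-finite space $(\tilde\Omega,\nu)$ and maps $Z_s:\tilde\Omega\to\Omega$, each of law $\mu$, with the following property. If $\mathcal G_s=\sigma(Z_{s'}:s'\ge s)$ and $\mathbb E_0=\mathbb E[\,\cdot\mid Z_0]$, then for $a\le s$,
$$\mathbb E[g(Z_a)\mid\mathcal G_s]=(T_{s-a}g)(Z_s),\qquad \mathbb E_0[g(Z_s)]=(T_sg)(Z_0).$$
Here $Z$ is the stationary reversible Markov process with transition operators $T_t$. As usual, $\Omega$ may be taken to be standard Borel: pass to a countably generated invariant $\sigma$-algebra, and then to an isomorphic measure algebra.

It follows that
$$(T_{t-a}g)(Z_0)=\mathbb E_0\,\mathbb E[g(Z_a)\mid\mathcal G_{t/2}]\qquad(t\ge2a\ge0).\tag{3}$$
Doob's inequality and duality then give, for finitely many times $\tau_i\ge 0$ and nonnegative functions $h,h_i$,
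$$\|\max_iT_{\tau_i}h\|_2\le2\|h\|_2,\qquad\Big\|\sum_iT_{\tau_i}h_i\Big\|_2\le2\Big\|\sum_ih_i\Big\|_2.\tag{4}$$

**(F3) Analyticity and the Littlewood–Paley–Stein inequality.** Let $1<p<\infty$. On $L^p(\Omega;X)$, the semigroup has a bounded holomorphic extension to a sector $|\arg z|<\omega$. The angle and the bound depend only on $X$ and $p$ ([P1, Remark 1.8]; see [X, Section 2]). By [X, Theorem 2], for $j\ge1$,
$$\Big\|\Big(\int_0^\infty|t^j\partial_t^jT_tf|^q\frac{dt}t\Big)^{1/q}\Big\|_p\le C_{p,j}\|f\|_p.\tag{5}$$
For $f\in L^p(\Omega;X)$, expansion in power series gives a version of $T_tf(x)$ that is smooth in $t>0$ for a.e. $x$, as in [S, p. 72]. We always use this version.

## 3. Norms that control variation and jumps

The jump functional is not subadditive, so we replace it by norms. For $n\ge1$, put
$$D_n(u)=\sup_{s_1\le t_1\le\dots\le s_n\le t_n}\sum_{i=1}^n|u(t_i)-u(s_i)|,\qquad W_n(u)=\sup|u|+n^{-1/q'}D_n(u).$$
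Call $\rho$ *admissible* if $\rho=\sum_nc_nW_n$ with $c_n\ge0$ and $\sum_nc_n=1$. Such a $\rho$ is a norm, possibly infinite, and
$$\sup|u|\le\rho(u)\le\sup|u|+\operatorname{Var}(u),$$
where $\operatorname{Var}$ is total variation.

The value $\rho(u)$ is the supremum of the values of $\rho$ on finite restrictions of $u$. Moreover, $\rho$ is lower semicontinuous under pointwise convergence, does not increase under monotone changes of variable, and satisfies Minkowski's integral inequality.

**Lemma 1.** *(a) If $\lambda N_\lambda(u)^{1/q}>\alpha$, then $W_n(u)>\alpha$ for $n=\lfloor(\alpha/\lambda)^q\rfloor+1$.*

*(b) For $r>q$ there is an admissible $\rho$ with $V_r\le C_{q,r}\,\rho$.*

*Proof.* (a) We have $N_\lambda(u)\ge n$, so $W_n(u)\ge\lambda n^{1/q}>\alpha$.

(b) Along any increasing sequence of times, the $k$-th largest increment is at most $D_k(u)/k\le k^{-1/q}W_k(u)$. Grouping the indices $k$ dyadically gives
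$$V_r(u)\le W_1(u)+\sum_{j\ge0}2^{-j(1/q-1/r)}W_{2^j}(u).\qquad\square$$

The function $\Phi_{m,P}$ is increasing and satisfies $\Phi_{m,P}(2s)\le C\Phi_{m,P}(s)$. Hence it suffices to prove the upper bounds in Theorems A and C with an admissible $\rho$ in place of $\mathcal V$, with constants independent of $\rho$. We fix such a $\rho$ from now on.

Our Fourier transform is $\hat\phi(\xi)=\int\phi(s)e^{-is\xi}ds$. The *spectrum* of a bounded function is the support of its distributional Fourier transform.

**Lemma 2.** *(a) If $w\in C^1(\mathbb R;X)$, then $\rho(w)\le C(\|w\|_{L^q(\mathbb R)}+\|w'\|_{L^q(\mathbb R)})$.*

*(b) If $b:\mathbb R\to X$ is bounded and continuous with spectrum in $[-K,K]$, then*
$$\rho(b^{(m)})\le C_mK^m\rho(b|_{\mathbb Z/K}).$$

*Proof.* Suppose that $w=\sum_jw_j$, where $w_j$ vanishes outside $[j,j+1)$. Since $2n$ points meet at most $2n$ of these intervals,
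$$D_n(w)\le\sup_{\#J\le2n}\sum_{j\in J}\operatorname{Var}(w_j).\tag{6}$$

(a) Take $w_j=w1_{[j,j+1)}$ and $\sigma_j=\int_j^{j+1}(|w|+|w'|)$. Then $\sup|w_j|\le\sigma_j$ and $\operatorname{Var}(w_j)\le3\sigma_j$. Apply (6) and Hölder's inequality.

(b) By scaling, assume $K=1$. Choose a Schwartz function $\phi$ with $\hat\phi=1$ near $[-1,1]$ and $\operatorname{supp}\hat\phi\subset[-2,2]$. Then $b^{(m)}=\phi^{(m)}*b$. So all derivatives of $b$ are bounded, and it suffices to treat $m=0$.

Put $\Delta b(s)=b(s+1)-b(s)$, and define a Schwartz function $\eta$ by $\hat\eta(\xi)=i\xi\hat\phi(\xi)/(e^{i\xi}-1)$. Then $b'=\eta*\Delta b$. The Schwartz function $y\mapsto\eta(s-y)\Delta b(y)$ has spectrum in $[-3,3]\subset(-2\pi,2\pi)$. Poisson summation therefore gives
$$b'(s)=\sum_{j\in\mathbb Z}\eta(s-j)\Delta b(j).$$
Consequently
$$\beta_j:=\int_j^{j+1}|b'|\le\sum_{l\in\mathbb Z}|\Delta b(j-l)|\int_l^{l+1}|\eta|.$$
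This shows that $\beta_j\le2\|\eta\|_1\sup_{\mathbb Z}|b|$, and that $\sum_{j\in J}\beta_j\le2\|\eta\|_1D_n(b|_{\mathbb Z})$ whenever $\#J\le2n$.

Now write $b(s)=b(\lfloor s\rfloor)+\sum_jw_j(s)$ with $w_j=(b-b(j))1_{[j,j+1)}$. We have $\sup|w_j|\le\beta_j$ and $\operatorname{Var}(w_j)\le2\beta_j$. By (6), $W_n(b)\le CW_n(b|_{\mathbb Z})$ for every $n$. $\square$

The linear dependence on $p'$ in the next lemma is essential.

**Lemma 3.** *Let $M^i_j=\mathbb E[G_i\mid\mathcal F^i_j]$, $1\le i\le I$, be finite $X$-valued martingales on a space with measure $\nu$, each with its own $\sigma$-finite filtration. Let $U$ be the concatenated sequence*
$$0,\ M^1,\ 0,\ M^2,\ 0,\ \dots,\ M^I,\ 0,$$
*where each block may be written forwards or backwards. Then*
$$\|\rho(U)\|_p^p\le Cp'\sum_i\|G_i\|_p^p\qquad(1<p\le3/2),$$
*with $C$ independent of $p$ and $I$. If $I=1$, then $\|\rho(U)\|_p\le C_p\|G_1\|_p$ for all $1<p<\infty$.*

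*Proof.* By Minkowski's inequality we may assume $\rho=W_n$. Fix $\alpha>0$ and put $\lambda=\alpha n^{-1/q}$.

For $M=M^i$, set $\tau_0=-1$ and $M_{-1}=0$. Let $\tau_{k+1}$ be the first $j>\tau_k$ with $|M_j-M_{\tau_k}|>\lambda$, or $\infty$ if there is none. Define
$$Y_i=\max\Big\{\sup_j|M_j|,\ \Big(\sum_{k\ge1:\,\tau_k<\infty}|M_{\tau_k}-M_{\tau_{k-1}}|^q\Big)^{1/q}\Big\}.$$
Apply Doob's inequality to $M$, and apply (F1) to $(M_{\tau_k\wedge J})_{k\ge1}$, where $J$ is the last index. This gives
$$\nu\{Y_i>y\}\le C_py^{-p}\|G_i\|_p^p\qquad(y>0,\ 1\le p<\infty).\tag{7}$$

Form $\bar U$ from $U$ by replacing $M_j$ with $M_{\tau_k}$ for $\tau_k\le j<\tau_{k+1}$ in every block. Then $\sup|U-\bar U|\le\lambda$. Each selected increment exceeds $\lambda$, so $\operatorname{Var}(\bar U)\le2\lambda^{1-q}\sum_iY_i^q$. The factor $2$ accounts for the returns to $0$. Hence
$$n^{-1/q'}D_n(U)\le2\alpha+2\alpha^{1-q}\sum_iY_i^q .$$
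It follows that
$$\{W_n(U)>5\alpha\}\subset\Big\{\sum_iY_i^q>\alpha^q\Big\}.\tag{8}$$

For $p\in\{1,7/4\}$ we have $p<q$. So (7) and (8) imply
$$\nu\{W_n(U)>5\alpha\}\le\sum_i\int\min(Y_i/\alpha,1)^q\,d\nu\le C\alpha^{-p}\sum_i\|G_i\|_p^p .$$
The map $(G_i)_i\mapsto W_n(U)$ is sublinear. Marcinkiewicz interpolation gives
$$\|W_n(U)\|_p^p\le C\Big(\frac1{p-1}+\frac1{7/4-p}\Big)\sum_i\|G_i\|_p^p\qquad(1<p<7/4),$$
which proves the first claim. If $I=1$, then (7) and (8) give weak type $(p,p)$ for every $1\le p<\infty$, and we interpolate again. $\square$

For finite sequences, Jensen's inequality gives $\rho(\mathbb E_0U)\le\mathbb E_0\rho(U)$. So Lemma 3 and (3) with $a=0$ yield
$$\|\rho(T_tf:t>0)\|_p\le C_p\|f\|_p\qquad(1<p<\infty).\tag{9}$$

## 4. The filling scheme

Fix $f\in L^1(\Omega;X)$ and a finite set $\Lambda\subset(0,\infty)$.

**Lemma 4.** *There are functions $g_a\in L^1(\Omega;X)$, $a\in\Lambda$, and a set $\Omega^*$ such that $h=\sum_a|g_a|$ satisfies*
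$$h\le1,\qquad\mu(\Omega^*)\le\|h\|_1\le\|f\|_1,$$
*and*
$$T_tf=\sum_{a\le t}T_{t-a}g_a\quad\text{a.e. on }\Omega\setminus\Omega^*,\text{ for all }t\in\Lambda .$$

*Proof.* Write $\Lambda=\{a_1<\dots<a_J\}$, and put $a_0=0$, $r_0=f$ and $h_0=0$. Define recursively
$$y_j=T_{a_j-a_{j-1}}r_{j-1},\qquad\theta_j=\min\Big(1,\frac{1-h_{j-1}}{|y_j|}\Big),$$
with $\theta_j=1$ where $y_j=0$, and
$$g_{a_j}=\theta_jy_j,\qquad r_j=(1-\theta_j)y_j,\qquad h_j=h_{j-1}+|g_{a_j}|.$$
Then $h_j\le1$, and $h_j=1$ wherever $r_j\ne0$. Also
$$\|g_{a_j}\|_1+\|r_j\|_1=\|y_j\|_1\le\|r_{j-1}\|_1,$$
so $\|h\|_1\le\|f\|_1$. By induction,
$$T_{a_j}f=\sum_{i\le j}T_{a_j-a_i}g_{a_i}+r_j .$$
Take $\Omega^*=\{h=1\}$. $\square$

Let $\bar a$ be the least number in $\{2^k:k\in\mathbb Z\}$ with $\bar a\ge a$, so that $\bar a<2a$. Off $\Omega^*$, and for $t\in\Lambda$, we have $T_tf=F(t)+Q(t)$, where
$$F(t)=\sum_{a:\ 2\bar a\le t}T_{t-a}g_a,\qquad Q(t)=\sum_{a:\ a\le t<2\bar a}T_{t-a}g_a .\tag{10}$$

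**Lemma 5.** *For $1<p\le3/2$ we have $\|\rho(F)\|_p^p\le Cp'\|f\|_1$, with $C$ independent of $p$ and $\Lambda$.*

*Proof.* Let $b$ and $c$ range over $\{\bar a:a\in\Lambda\}$. Put
$$\tilde g_b=\sum_{a:\ \bar a=b}T_{b-a}g_a,\qquad k_b=|\tilde g_b|,\qquad k=\sum_bk_b .$$
Then $F(t)=\sum_{b\le t/2}T_{t-b}\tilde g_b$. By positivity, $k\le\sum_aT_{\bar a-a}|g_a|$. Using (4) and $h\le 1$, we get
$$\|k\|_1\le\|f\|_1,\qquad\|k\|_2^2\le4\|h\|_2^2\le4\|f\|_1 .$$

On the space given by (F2), put $G=\sum_b\tilde g_b(Z_b)$ and $\Gamma=\sum_bk_b(Z_b)$, so that $|G|\le\Gamma$. By (3),
$$F(t)(Z_0)=\mathbb E_0\Big[\mathbb E[G\mid\mathcal G_{t/2}]-\sum_{b>t/2}\tilde g_b(Z_b)\Big].$$
The first term in the bracket is a reverse martingale in $t$. The second has supremum and total variation at most $\Gamma$. By Lemma 3,
$$\|\rho(F)\|_p^p\le Cp'\|\Gamma\|_p^p\le Cp'\big(\|\Gamma\|_1+\|\Gamma\|_2^2\big).$$

Clearly $\|\Gamma\|_1=\|k\|_1$. For $c\le b$, the spectral theorem gives $\|T_{b-c}-T_b\|_{L^2\to L^2}\le c/b$, because $0\le x^{1-\theta}-x\le\theta$ for $0<x\le1$ and $0\le\theta\le1$. Hence
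$$\begin{aligned}\|\Gamma\|_2^2&\le2\sum_{c\le b}\langle T_{b-c}k_c,k_b\rangle\\&\le2\big\langle\max_bT_bk,\,k\big\rangle+2\sum_{c\le b}\frac cb\|k_c\|_2\|k_b\|_2\\&\le4\|k\|_2^2+4\sum_b\|k_b\|_2^2\ \le\ 8\|k\|_2^2 .\end{aligned}$$
In the last line we used (4), the Cauchy–Schwarz inequality, and the fact that $b$ and $c$ are powers of $2$. $\square$

**Proposition 6.** *For $f\in L^1(\Omega;X)$, an integer $K\ge1$ and $1<p\le3/2$,*
$$\int_\Omega\min\big\{\rho(T_tf:t\in\Lambda_K),1\big\}^p\,d\mu\le Cp'K^{p-1}\|f\|_1,$$
*with $C$ independent of $p$ and $K$.*

*Proof.* By monotone convergence, it suffices to treat a finite set $\Lambda\subset\Lambda_K$. The set $\Omega^*$ contributes at most $\|f\|_1$, and Lemma 5 controls $F$. It remains to estimate $Q$.

Split the points $a=e^{j/K}$ of $\Lambda$ into $2K$ classes $\mathcal C$ according to $j$ modulo $2K$. Write $Q=\sum_{\mathcal C}Q_{\mathcal C}$ accordingly. Within a class, the intervals $[a,2\bar a)\subset[a,4a)$ are disjoint, because $e^2>4$.

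For $t\in\Lambda$ define
$$U_{\mathcal C}(t)=\mathbb E[g_a(Z_0)\mid\mathcal G_{(t-a)/2}]\quad\text{if }t\in[a,2\bar a)\text{ with }a\in\mathcal C,$$
and $U_{\mathcal C}(t)=0$ otherwise. By (F2), $Q_{\mathcal C}(t)(Z_0)=\mathbb E_0U_{\mathcal C}(t)$. Up to a monotone change of variable, $U_{\mathcal C}$ is a concatenation as in Lemma 3. Since $|g_a|\le1$,
$$\|\rho(Q_{\mathcal C})\|_p^p\le Cp'\sum_{a\in\mathcal C}\|g_a\|_p^p\le Cp'\sum_{a\in\mathcal C}\|g_a\|_1 .$$
By Hölder's inequality,
$$\|\rho(Q)\|_p^p\le(2K)^{p-1}\sum_{\mathcal C}\|\rho(Q_{\mathcal C})\|_p^p\le Cp'K^{p-1}\|f\|_1.\qquad\square$$

### Proof of the upper bounds in Theorem C

For (a), apply Proposition 6 to $f/\alpha$ with $p=1+1/(2+\log K)$.

For (b), first let $f\in L^1\cap L^\infty$. Then $v(s)=T_{e^s}f$ is bounded and continuous in $s$ almost everywhere on $\Omega$, and $A^\varphi_{e^s}f=\varphi*v(s)$.

Take $\Lambda=\{e^{j/K}:|j|\le K^2\}$. For $u:\Lambda\to X$, let $u^\sharp$ equal $u(e^{j/K})$ on $[j/K,(j+1)/K)$ for $|j|\le K^2$, and $0$ elsewhere. Then $\rho(u^\sharp)\le3\rho(u)$. Put $v_K=(T_tf:t\in\Lambda)^\sharp$. Off $\Omega^*$, (10) and Minkowski's inequality give
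$$\rho(\varphi*v_K)\le3\|\varphi\|_1\,\rho(F)+2\operatorname{Var}(\varphi)\int_{\mathbb R}|Q^\sharp(s)|\,ds .$$
For $a\in\Lambda$, the interval $[a,2\bar a)$ contains at most $2K$ points of $\Lambda$. Therefore
$$\int_\Omega\int_{\mathbb R}|Q^\sharp|\,ds\,d\mu\le2\sum_a\|g_a\|_1\le2\|f\|_1 .$$
Lemma 5 with $p=3/2$ and Chebyshev's inequality now give $\mu\{\rho(\varphi*v_K)>1\}\le C_\varphi\|f\|_1$.

As $K\to\infty$, dominated convergence gives $\varphi*v_K\to\varphi*v$ pointwise. By lower semicontinuity and Fatou's lemma, $\mu\{\rho(\varphi*v)>1\}\le C_\varphi\|f\|_1$. Homogeneity gives the bound at every level $\alpha$.

Finally, approximate a general $f\in L^1$ by functions in $L^1\cap L^\infty$. Since $\rho$ dominates the supremum norm, a subsequence of their orbits converges uniformly in $t$, almost everywhere. The limit is a continuous version of $A_t^\varphi f$ and satisfies the same inequality. $\square$

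## 5. Proof of Theorem A

**Lemma 7.** *There is $c>0$, depending only on $X$ and $q$, with the following property. Let $f\in L^q(\Omega;X)$, $v(s)=T_{e^s}f$ and $K\ge1$. Then, almost everywhere,*
$$\rho(v^{(m)})\le C_mK^m\rho(T_tf:t\in\Lambda_K)+\mathcal E,\qquad\text{where}\quad\|\mathcal E\|_q\le C_me^{-cK}\|f\|_q .$$

*Proof.* Let $Y=L^q(\Omega;X)$. By (F3), $v$ extends to a bounded holomorphic $Y$-valued function on the strip $|\operatorname{Im}z|<\omega$. Choose $0<\theta<\omega$ so small that $|\arg(e^{i\theta}-\frac12)|<\omega$. The semigroup law gives
$$v'(s\pm i\theta)=2e^{\pm i\theta}\,T_{e^s(e^{\pm i\theta}-1/2)}\,v'(s-\log2).$$
By (5), the function $w(s)=v'(s+i\theta)+v'(s-i\theta)$ therefore satisfies
$$\|w\|_{L^q(\mathbb R;Y)}\le C\|f\|_q .$$
Testing against $C_c^\infty$ functions of $\xi$ and shifting contours gives the identity of $Y$-valued distributions
$$\hat w=2i\xi\cosh(\theta\xi)\,\hat v .$$

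Choose a Schwartz function $\chi$ with $\hat\chi=1$ on $[-\frac12,\frac12]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Put $b=K\chi(K\,\cdot)*v$ and $d=v-b$. For $j\ge0$ we then have $d^{(j)}=\kappa_j*w$, where
$$\hat\kappa_j(\xi)=\frac{(i\xi)^{j-1}\big(1-\hat\chi(\xi/K)\big)}{2\cosh(\theta\xi)} .$$
This is a Schwartz function vanishing for $|\xi|\le K/2$. Hence
$$\|\kappa_j\|_1\le C\big(\|\hat\kappa_j\|_2+\|(\hat\kappa_j)'\|_2\big)\le C_je^{-\theta K/4}.$$
Young's inequality, Fubini's theorem and Lemma 2(a) give
$$\|\rho(d^{(j)})\|_q\le C_je^{-\theta K/4}\|f\|_q .$$

By (9), $v(\cdot)(x)$ is bounded for a.e. $x$. So $b(\cdot)(x)$ is bounded and has spectrum in $[-K,K]$. Lemma 2(b) yields
$$\begin{aligned}\rho(v^{(m)})&\le C_mK^m\rho(b|_{\mathbb Z/K})+\rho(d^{(m)})\\&\le C_mK^m\rho(v|_{\mathbb Z/K})+C_mK^m\rho(d)+\rho(d^{(m)}).\end{aligned}$$
Let $\mathcal E$ be the sum of the last two terms, and take $c=\theta/8$. $\square$

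*Proof of Theorem A.* Write $v(s)=T_{e^s}f$. At $t=e^s$, the function $t^m\partial_t^mT_tf$ is a fixed linear combination of $v^{(j)}(s)$, $0\le j\le m$. Also $\Phi_{j,P}\le\Phi_{m,P}$ for $j\le m$. By scaling and Lemma 1, it suffices to prove, for every $m$, that
$$\mu\{\rho(v^{(m)})>3\}\le C\mathcal I,\qquad\text{where}\quad\mathcal I=\int\Phi_{m,P}(|f|)\,d\mu.\tag{11}$$

Assume first that $f$ is bounded. Write $f$ as a finite sum $\sum_{k\ge0}f_k$, where
$$f_0=f1_{\{|f|\le1\}},\qquad f_k=f1_{\{|f|>1,\ 2^{k-1}<\ell(|f|)\le2^k\}}\quad(k\ge1).$$
Let $v_k(s)=T_{e^s}f_k$. By the definition of $\Phi_{m,P}$,
$$\|f_0\|_P^P+\sum_{k\ge1}k2^{km}\|f_k\|_1\le C\mathcal I.\tag{12}$$

*The small values.* We have $\|\rho(v_0^{(m)})\|_P\le C\|f_0\|_P$. For $m=0$ this is (9). For $m\ge1$ it follows from Lemma 2(a) and (5). Thus
$$\mu\{\rho(v_0^{(m)})>1\}\le C\mathcal I .$$

*The sampling errors.* Fix an integer $B\ge2/c$ and put $K_k=B2^k$. For $k\ge1$, Lemma 7 gives $\rho(v_k^{(m)})\le Y_k+\mathcal E_k$, where
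$$Y_k=C_mK_k^m\,\rho(T_tf_k:t\in\Lambda_{K_k}).$$
Since $|f_k|\le e^{2^k}$,
$$\|\mathcal E_k\|_q\le Ce^{-2\cdot2^k}e^{2^k}\|f_k\|_1^{1/q}\le C2^{-k}\mathcal I^{1/q}.$$
Hence $\mu\{\sum_k\mathcal E_k>1\}\le C\mathcal I$.

*The main terms.* Put $y_k=\min(Y_k,1)$ and $p_k=1+\frac1{2k}$. Then $p_k'=2k+1$ and $K_k^{p_k-1}\le\sqrt{2B}$. Proposition 6, applied to $C_mK_k^mf_k$, gives
$$\int y_k^{p_k}\,d\mu\le Ck2^{km}\|f_k\|_1 .$$
If $y_k>4^{-k}$, then $y_k^{p_k-1}>\frac12$. So in all cases
$$y_k\le4^{-k}+2y_k^{p_k}.$$
Where $\sum_kY_k>1$ we have $\sum_ky_k\ge1$, and therefore $\sum_ky_k^{p_k}\ge\frac13$. By (12),
$$\mu\Big\{\sum_kY_k>1\Big\}\le3\sum_k\int y_k^{p_k}\,d\mu\le C\mathcal I .$$
These three estimates prove (11) for bounded $f$.

For general $f$, let $f^{[n]}=f1_{\{|f|\le n\}}$. For every $\alpha>0$, dominated convergence gives
$$\int\Phi_{m,P}\big(|f-f^{[n]}|/\alpha\big)\,d\mu\to0 .$$
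Apply (11), with orders $0,\dots,m$, to multiples of $f^{[n]}-f^{[n']}$. It shows that the orbits $s\mapsto T_{e^s}f^{[n]}$ and their first $m$ derivatives are Cauchy in measure for the supremum norm. Along a subsequence, they all converge uniformly on $\mathbb R$, almost everywhere on $\Omega$.

Since $\|f-f^{[n]}\|_1\to0$, the limit is a $C^m$ version of $v$. Inequality (11) passes to the limit by lower semicontinuity and Fatou's lemma. $\square$

*Proof of the Corollary.* Choose simple functions $f_n\to f$ a.e. with $|f_n|\le2|f|$. They have supports of finite measure, so the conclusions hold for them by the scalar $L^2$ theory [S, Chapter III]. We have $|T_t(f-f_n)|\le T_t|f-f_n|$. By the scalar case of Theorem A, $\sup_tT_t|f-f_n|\to0$ in measure. Hence a subsequence of $T_tf_n$ converges uniformly in $t$, almost everywhere, to a version of $T_tf$. Both conclusions follow. $\square$

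## 6. Sharpness

We construct a reversible chain in which unit masses reach the sites $0,1,2,\dots$ at times close to $1,2,3,\dots$. After arriving, each mass spreads over about $s$ sites in time $s$. Near the most recent arrival, a fixed proportion of the dyadic scales then contribute a constant each.

**Lemma 8.** *Let $L\ge2$, $N=2^L$, $n=4N^2$ and $H\ge H_L:=(n(N+3))^n$. There are a symmetric diffusion semigroup on a finite probability space, a set $A$ with $\mathbb P(A)\le1/H$, and a set $S$ with $\mathbb P(S)\ge1/4$, with the following property. For each $z\in S$ there is $x\in\{0,\dots,N-1\}$ such that*
$$T_t(H1_A)(z)\ge c_0L\qquad\text{for all }t\in[x+3,x+4].$$
*Here $c_0>0$ is an absolute constant.*

*Proof.* Put $\delta=H^{-1/n}$, so that $\delta n(N+3)\le1$. The states are the pairs $(x,j)$ of integers with $0\le x<N$ and $0\le j\le n$. Give $(x,j)$ the weight $\delta^j$. The total weight lies between $N$ and $2N$; normalize it to obtain $\mathbb P$.

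Let $I_l(x)$ be the dyadic block of $2^l$ consecutive integers containing $x$. Consider the continuous-time chain with these moves:

- For $j\ge1$, it moves from $(x,j)$ down to $(x,j-1)$ at rate $n/(x+1)$.
- For $j\ge1$, it moves from $(x,j-1)$ up to $(x,j)$ at rate $\delta n/(x+1)$.
- For each $l=1,\dots,L$, an independent clock rings at rate $2^{-l}$. If the chain is then at $(x,0)$, it moves to a uniformly chosen point of $I_l(x)\times\{0\}$.

Detailed balance holds, so the transition probabilities $p_t$ define a symmetric diffusion semigroup. Let $A=\{j=n\}$. Then $\mathbb P(A)\le\delta^n=1/H$, and reversibility gives
$$T_t(H1_A)(x,0)=\sum_{y=0}^{N-1}p_t\big((y,n),(x,0)\big).\tag{13}$$

Fix $x$ and $t\in[x+3,x+4]$. Call $l\in\{2,\dots,L\}$ *good* if $x$ lies in the right half of $I_l(x)$. Let $l$ be good, and let $y$ lie in the first quarter of $I_l(x)$. Then $2^{l-2}\le x-y\le2^l-1$. Start the chain at $(y,n)$.

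Generate the upward moves by thinning an independent Poisson clock of rate $\delta n$. With probability at least $e^{-1}$, this clock does not ring before time $N+3\ge t$. On that event the chain agrees, up to time $t$, with the chain that has no upward moves.

The latter chain reaches $(y,0)$ at a time $\tau$ that is a sum of $n$ independent exponential variables of rate $n/(y+1)$. So $\tau$ has mean $y+1$ and variance $(y+1)^2/n\le\frac14$. With probability at least $\frac34$ we have $|\tau-y-1|\le1$, and then
$$2^{l-2}\le x-y+1\le t-\tau\le x-y+4\le2^{l+1}.$$

Given such a $\tau$, clock $l$ rings during $(\tau,t]$ with probability at least $1-e^{-1/4}$. Independently, no clock of larger index rings during $(\tau,t]$ with probability at least $e^{-2}$. Conditionally on these events, the position at time $t$ is uniform on $I_l(x)\times\{0\}$. Therefore
$$p_t\big((y,n),(x,0)\big)\ge c_12^{-l},\qquad c_1=\tfrac34e^{-3}(1-e^{-1/4}).$$

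There are $2^{l-2}$ such points $y$. They lie in $I_l(x)\setminus I_{l-1}(x)$, so different good $l$ give disjoint sets of points. By (13), each good $l$ contributes at least $c_1/4$.

Whether $l$ is good is decided by one binary digit of $x$. So at least half of all $x$ have at least $(L-1)/2$ good indices. The corresponding states $(x,0)$ form a set $S$ with $\mathbb P(S)\ge\frac14$. Take $c_0=c_1/16$. $\square$

*Optimality in Theorem C(a).* If $K\ge N+3$, then $\Lambda_K$ meets every interval $[x+3,x+4]$ with $0\le x<N$. Take the largest $L$ with $2^L+3\le K$. Since $\|H1_A\|_1\le1$, Lemma 8 shows that the weak $(1,1)$ norm of $\sup_{t\in\Lambda_K}|T_t\,\cdot\,|$ can be at least $c\log K$ for all large $K$. $\square$

*Proof of Theorem B.* We have $\log\log H_L\le CL$. Given a large $H$, apply Lemma 8 with the largest $L$ such that $H_L\le H$. We obtain a finite reversible chain, a set $A$, and a finite set $\Theta$ of positive integers such that
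$$\mathbb P(A)\le\frac1H,\qquad\mathbb P\Big\{\max_{t\in\Theta}T_t(H1_A)\ge c\log\log H\Big\}\ge\frac14.\tag{14}$$

By the hypothesis on $\Psi$, we can choose large numbers $s_i\uparrow\infty$ with
$$\log\log s_i\ge i2^i,\qquad\Psi(s_i)\le\frac{s_i\log\log s_i}{i2^i}.$$
Apply (14) with $H=i^{-1}s_i\log\log s_i$, which is at least $s_i$. Denote the resulting objects by $\Omega_i$, $\mathbb P_i$, $T^{(i)}$, $A_i$ and $\Theta_i$, and put $f_i=s_i1_{A_i}$. Then
$$s_i\mathbb P_i(A_i)\le2^{-i},\qquad\Psi(s_i)\mathbb P_i(A_i)\le2^{-i},\qquad\mathbb P_i\Big\{\max_{t\in\Theta_i}T^{(i)}_tf_i\ge ci\Big\}\ge\frac14 .$$
Rescale time in each chain by a rational factor, so that $\Theta_i\subset(0,1/i)$ for even $i$ and $\Theta_i\subset(i,\infty)$ for odd $i$.

Let $T_t=\bigotimes_iT_t^{(i)}$ on the product probability space. This is a symmetric diffusion semigroup. It is strongly continuous because functions of finitely many coordinates are dense in $L^2$.

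Put $f=\sup_if_i$, where $f_i$ depends on the $i$-th coordinate. Almost surely only finitely many $f_i$ are nonzero. Hence $\int f\le1$ and $\int\Psi(f)\le\Psi(0)+1$.

By positivity, $T_tf\ge T_t^{(i)}f_i$. The events $\{\max_{t\in\Theta_i}T_t^{(i)}f_i\ge ci\}$ are independent and have probability at least $\frac14$. By the Borel–Cantelli lemma, almost surely they occur for infinitely many even $i$ and for infinitely many odd $i$. Both upper limits are therefore infinite. $\square$
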